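\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\U}{\mathcal U}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\J}{\mathcal J}
\newcommand{\A}{\mathcal A}
\newcommand{\Sch}{\mathfrak S}
\newcommand{\IL}{\mathbb L}
\newcommand{\CO}{\mathrm{CO}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\uhr}{\upharpoonright}
\newcommand{\rand}{\sqsubseteq^{\mathrm{random}}}

\title[Prohorov spaces and Polish spaces]{Universally measurable Prohorov spaces are consistently Polish}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that it is consistent with ZFC that every universally measurable separable metrizable Prohorov space is Polish. In the same model, every consonant separable metrizable space is Polish.
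\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the class of spaces for which Prohorov's theorem is true. All spaces are assumed to be separable and metrizable. A set $M$ of Borel probability measures on a space $Y$ is \emph{uniformly tight} if for every $\e>0$ there is a compact $L\subset Y$ with $\nu(L)\geq 1-\e$ for all $\nu\in M$. The space $Y$ is \emph{Prohorov} if all weakly compact sets of Radon probability measures on $Y$ are uniformly tight. It is \emph{universally measurable} if all Borel probability measures on $Y$ are Radon. Polish spaces have both properties \cite{Pro56}. Preiss \cite{Pre73} showed that $\mathbb Q$ is not Prohorov and that coanalytic Prohorov spaces are Polish. Under additional axioms there are universally measurable Prohorov spaces which are not Polish \cite{Cox83}. Whether it is consistent that there are none has been an open problem, see \cite[\S 8.10]{Bog07}.

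The problem has a topological counterpart. A family $\HH$ of open subsets of $Y$ is \emph{Scott open} if it is closed under open supersets, and whenever a union of open sets belongs to $\HH$, so does a finite subunion. The space $Y$ is \emph{consonant} \cite{DGL95} if for every such $\HH$, each member of $\HH$ contains a compact set all of whose open neighborhoods are in $\HH$. The question whether consonant metrizable spaces are completely metrizable goes back to Nogura and Shakhmatov \cite{NogSha96}, and the known separable counterexamples require additional axioms. The next theorem settles both problems for separable metrizable spaces.

\begin{theorem}\label{main}
It is consistent with ZFC that the following are equivalent for every separable metrizable space $Y$:
\begin{enumerate}
\item $Y$ is Polish;
\item $Y$ is consonant;
\item $Y$ is universally measurable and Prohorov.
\end{enumerate}
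\end{theorem}

The model is obtained by a countable support iteration of length $\w_2$, without large cardinals. The iterands are the Miller forcing and Laver-type posets associated with filters constructed in the next section. All of them preserve outer measure, which makes the effect of each step permanent.

We shall work with remainders of compactifications. Recall that $X$ is \emph{Menger} if for any open covers $\U_n$, $n\in\w$, of $X$ there are finite $\mathcal V_n\subset\U_n$ such that each point lies in $\bigcup\mathcal V_n$ for some $n$. If ``some $n$'' can be replaced by ``all but finitely many $n$'', then $X$ is \emph{Hurewicz}. A subset $X$ of a compact space $Z$ is Hurewicz if and only if every $\sigma$-compact subset of $Z\setminus X$ is contained in a $G_\delta$-subset of $Z$ disjoint from $X$. A subset of $2^\w$ is Hurewicz if and only if all its continuous images in $\w^\w$ are $\leq^*$-bounded. See \cite{JMSS96} for these facts.

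By a \emph{$\sigma$-image} of $X\subset Z$ we mean a set
$$R[X]=\{e\in E:\exists x\in X\ (\la x,e\ra\in R)\},$$
where $Z,E$ are compact and $R\subset Z\times E$ is $\sigma$-compact. Continuous images are $\sigma$-images, and so are $\sigma$-images of $\sigma$-images. The Menger property passes to $\sigma$-images. We shall derive Theorem~\ref{main} from

\begin{theorem}\label{images}
It is consistent with ZFC that every Menger set $X\subset 2^\w$ which is not $\sigma$-compact has a Lebesgue non-measurable $\sigma$-image in $2^\w$.
\end{theorem}

The proof shares its use of reflection with the work of Repov\v{s} and Zdomskyy \cite{RepZdo20} on $M$-separable spaces. They reflect a space to an intermediate model and, following Laver \c{}\cite{Lav76}, approximate a name for an open set by ground model objects attached to the nodes of a tree. There are only countably many approximations, so a selection property of the reflected space handles all of them at once. Lemma~\ref{key} has the same form, with densities as approximations. It also builds on the proofs of Woodin and of Judah and Shelah \cite{JudShe90} that the Laver forcing preserves outer measure. Definition~\ref{def1} elaborates on the Fubini and Fatou properties of filters studied in \cite{KanRee00,Sol00}. Lemma~\ref{miller} is a one-step form of the argument of \cite{BlaLaf89,BlaShe89} behind the inequality $\mathfrak u<\mathfrak g$ used in \cite{RepZdo20}, and its application resembles \cite{Lar09}. The new ingredients are the filters of Lemmata~\ref{scheme} and \ref{filter}.

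In the opposite direction, the complement of any uncountable Rothberger subset of $2^\w$ is consonant and not Polish, see \cite{Jor20} and \cite[\S 1]{HSZ24}. Such sets exist under CH, so the equivalence in Theorem~\ref{main} is independent of ZFC.

Our argument uses universal measurability in Lemma~\ref{remainder}, and our model satisfies $\mathfrak c=\w_2$. Thus it leaves the following open.

\begin{question}
\begin{enumerate}
\item Is it consistent that all separable metrizable Prohorov spaces, universally measurable or not, are Polish?
\item Is the equivalence in Theorem~\ref{main} consistent with $\mathfrak c>\w_2$?
\end{enumerate}
\end{question}

\section{Proof of Theorem~\ref{main}}

Lemma~\ref{remainder} reduces Theorem~\ref{main} to Theorem~\ref{images}. The latter will be obtained from Lemmata~\ref{preserve}, \ref{scheme}, and \ref{filter} for Hurewicz sets, and from Lemma~\ref{miller} for the other Menger sets.

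We write $P$ for $2^\w$ with the usual product measure $\lambda$, and $[\sigma]$ for the cylinder given by $\sigma\in 2^{<\w}$. A \emph{hull} of $\Gamma\subset P$ is a Borel superset of $\Gamma$ of measure $\lambda^*(\Gamma)$. We shall often use that $\lambda^*$ is continuous on increasing sequences of arbitrary sets, and that a countable union of hulls is a hull of the union. For a space $Z$, let $K(Z)$ be the space of its non-empty compact subsets with the Vietoris topology, and let $\CO(Z)$ be the family of its clopen subsets.

\begin{lemma}\label{remainder}
Let $Z$ be a metrizable compactification of a non-empty universally measurable Prohorov space $Y$, and let $X=Z\setminus Y$. Then $X$ is Menger and all its $\sigma$-images in $P$ are measurable.
\end{lemma}
\begin{proof}
Let $E$ be compact, and let $R\subset Z\times E$ be closed with $R[Z]=E$. Let $M$ be a compact set of probability measures on $E$ which vanish on $R[C]$ for all compact $C\subset X$. We claim that
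\begin{itemize}
\item[$(*)$] for every $\e>0$ there is a compact $L\subset Y$ with $\nu(R[Z\setminus L])\leq\e$ for all $\nu\in M$.
\end{itemize}
The probability measures on $R$ with second marginal in $M$ form a compact set. Their first marginals vanish on compact subsets of $X$, and hence on $X$, by universal measurability. So these marginals form a compact set of Radon measures on $Y$, and there is a compact $L\subset Y$ to which all of them give measure at least $1-\e$. Choose a Borel map $z:E\to Z$ with $\la z(e),e\ra\in R$ for all $e$, and $z(e)\notin L$ for $e\in R[Z\setminus L]$. The image of any $\nu\in M$ under $z$ is one of the above marginals, which gives $(*)$.

It suffices to prove that $R[X]$ is measurable for closed $R\subset Z\times P$. Adding $\{y\}\times P$ to $R$ for some $y\in Y$, we may assume that $R[Z]=P$. Let $B$ be a $\sigma$-compact subset of $R[X]$ of maximal measure. If $\lambda(B)<1$, apply $(*)$ to the normalized restriction of $\lambda$ to $P\setminus B$. Since $R[X]\subset R[Z\setminus L]$, we get that $R[X]\setminus B$ is null.

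By a theorem of Gartside, Medini, and Zdomskyy (see \cite{Kru22}), $X$ is Menger if and only if all closed subspaces of $K(Y)$ are Baire. By Hurewicz's theorem, this is equivalent to $K(Y)$ containing no closed copy of $\mathbb Q$. Suppose that $Q$ is such a copy. Let $E$ be its closure in $K(Z)$, and let $R=\{\la z,e\ra:z\in e\in E\}$. Then $(*)$ applies to every compact set of probability measures on $Q$, and $E\setminus R[Z\setminus L]=\{e\in E:e\subset L\}$ is a compact subset of $Q$. Thus $Q$ is Prohorov, contradicting \cite{Pre73}.
\end{proof}

\begin{definition}\label{def1}
Let $\Omega$ be a countable set. All filters are proper.
\begin{enumerate}
\item A \emph{test} on $\Omega$ consists of a set $I$, a proper $\sigma$-ideal on $I$ whose members are called \emph{small}, and sets $\Omega_m(p,i)\subset\Omega$ for $m\in\w$, $p\in P$, and $i\in I$.
\item A filter $\G$ on $\Omega$ \emph{passes} this test if the following holds. Let $m\in\w$, $\Gamma\subset P$, and $r<\lambda^*(\Gamma)$. For $p\in\Gamma$ let $I_p\subset I$ be non-small, and let $A_{p,i}\in\G$ for all $i\in I_p$. Then
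$$\big\{a\in\Omega:\lambda^*\{p\in\Gamma:\exists i\in I_p\ (a\in A_{p,i}\cap\Omega_m(p,i))\}>r\big\}\in\G.$$
\item A filter $\G$ is \emph{Fubini} if $\{a:\lambda^*\{p\in\Gamma:a\in A_p\}>r\}\in\G$ whenever $r<\lambda^*(\Gamma)$ and $A_p\in\G$ for all $p\in\Gamma$.
\item Let $Z$ be compact and zero-dimensional, and let $X\subset Z$. A \emph{scheme} for $X$ consists of a proper $\sigma$-ideal $\J$ on $X$ and a Fubini filter $\Sch$ on $\CO(Z)$ such that:
\begin{itemize}
\item[(S1)] every $\U\in\Sch$ contains all clopen supersets of some compact $L\subset Z\setminus X$;
\item[(S2)] if $X'\subset X$, $X'\notin\J$, and $\U_x\in\Sch$ for all $x\in X'$, then $\{U:\exists x\in X'\cap U\ (U\in\U_x)\}\in\Sch$.
\end{itemize}
\end{enumerate}
\end{definition}

Next we describe the posets. Let $\G$ be a filter on $\Omega$. A subset of $\Omega$ is \emph{positive} if it meets all members of $\G$. A condition in $\IL(\G)$ is a tree $T\subset\Omega^{<\w}$ with a distinguished node, its \emph{stem}, which is comparable with all nodes, such that $\{a:t^\frown a\in T\}$ is positive for every $t\in T$ extending the stem. For such $t$, let $T_t$ be the condition with stem $t$ consisting of the nodes of $T$ comparable with $t$. We put $T'\leq T$ if $T'\subset T$ and the stem of $T'$ extends that of $T$. If the stems are equal, we write $T'\leq^0T$. The union of the stems in a generic filter is denoted by $\la a_m:m\in\w\ra$.

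We say that $T$ \emph{captures} an open dense set $D$ if every branch of $T$ passes through a node $t$ with $T_t\in D$. In this case these countably many conditions $T_t$ are predense below $T$. The next fact is standard.

\begin{lemma}\label{pure}
For every condition $T$, sentence $\varphi$, and open dense $D$, some $T'\leq^0T$ decides $\varphi$, and some $T'\leq^0T$ captures $D$.
\end{lemma}
\begin{proof}
Call $t$ good if $T_t$ has a $\leq^0$-extension with the required property. If $t^\frown a$ is good for a positive set of $a$, then $t$ is good: take the union of the witnesses, in the first case after passing to a positive set of them which decide $\varphi$ in the same way. So if the stem is not good, there is $T'\leq^0T$ without good nodes. But the stem of any $S\leq T'$ which decides $\varphi$, respectively belongs to $D$, is good.
\end{proof}

Let $\mathcal C$ be the set of all $f\in\CO(P)^\w$ with $\lambda(f(n))\leq 2^{-n}$ for all $n$. Write $f\sqsubseteq_ny$ if $y\notin f(k)$ for all $k\geq n$. A poset \emph{preserves $\rand$} if the following holds for every countable $N\prec H(\theta)$ containing it, with $\theta$ sufficiently large, and every $y\in P$ random over $N$. Suppose that $\dot f_0,\dots,\dot f_l\in N$ are names for elements of $\mathcal C$, that $f_0,\dots,f_l\in\mathcal C$, and that $\la q_k:k\in\w\ra\in N$ is a decreasing sequence with $q_k\Vdash\dot f_j\uhr k=f_j\uhr k$. Then some $N$-generic $q\leq q_0$ forces that $y$ is random over $N[\dot G]$ and that $f_j\sqsubseteq_ny$ implies $\dot f_j\sqsubseteq_ny$ for all $j,n$.

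The following results are quoted from \cite[Theorems 6.1.13 and 7.3.47, \S 6.3]{BarJud95}, see also \cite{Gol93,JudShe90}.

\begin{lemma}\label{iteration}
The Miller forcing preserves $\rand$, and so does every countable support iteration of posets preserving $\rand$. Such posets are proper, and ground model sets of outer measure $1$ retain outer measure $1$ after forcing with them.
\end{lemma}

Let $\dot O$ be an $\IL(\G)$-name for an open subset of $P$. A Borel function $g:P\to[0,1]$ \emph{approximates $\dot O$ at $T$} if for every $k$ some $T^k\leq^0T$ forces
\begin{equation}\label{approx}
\Big|\lambda(\dot O\cap[\sigma])-\int_{[\sigma]}g\,d\lambda\Big|\leq 2^{-k}\quad\text{for all }\sigma\in 2^{\leq k}.
\end{equation}
Such a $g$ always exists. Indeed, Lemma~\ref{pure} gives a $\leq^0$-decreasing sequence of conditions $T^k\leq^0 T$ such that $T^k$ confines each $\lambda(\dot O\cap[\sigma])$, $\sigma\in2^{\leq k}$, to a closed interval of length $2^{-k}$. The limiting values define a measure dominated by $\lambda$, and we let $g$ be its density. Note that if $g$ approximates $\dot O$ at $T$ and $T\Vdash\lambda(\dot O\cap[\sigma])\in[c,d]$, then $\int_{[\sigma]}g\,d\lambda\in[c,d]$.

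All that we need to know about $\IL(\G)$ comes from the next lemma.

\begin{lemma}\label{key}
Suppose that $\G$ passes a test and $g$ approximates $\dot O$ at $T$. Let $N\prec H(\theta)$ be countable and contain all these objects, and let $y$ be random over $N$ with $g(y)<1$. Then there are $i\in I$ and an $N$-generic $T^*\leq^0T$ forcing that $y\notin\dot O$, that $y$ is random over $N[\dot G]$, and that $\dot a_m\in\Omega_m(y,i)$ for all but finitely many $m$.
\end{lemma}
\begin{proof}
An \emph{array} consists of a number $m$, positive sets $B_k$ for $k\in\w$, and Borel functions $h,h_{k,a}:P\to[0,1]$ for $a\in B_k$, such that
$$\Big|\int_{[\sigma]}(h_{k,a}-h)\,d\lambda\Big|\leq2^{1-k}\quad\text{for all }\sigma\in2^{\leq k}.$$
Given an array, set
$$B_k(p,i)=\{a\in B_k\cap\Omega_m(p,i):h_{k,a}(p)<1\},$$
and let $I_p$ be the set of those $i$ for which no $B_k(p,i)$ is positive. We claim that
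$$\Gamma=\{p:h(p)<1\text{ and }I_p\text{ is not small}\}$$
is null. Let $H\subset\{p:h(p)<1\}$ be a hull of $\Gamma$. Fix $k$ and apply Definition~\ref{def1}(2) to $A_{p,i}=\Omega\setminus B_k(p,i)$ and $r=\lambda(H)-2^{-k}$. The resulting member of $\G$ contains some $b_k\in B_k$. Then $h_{k,b_k}=1$ on a subset of $H$ of measure greater than $\lambda(H)-2^{-k}$. The functions $h_{k,b_k}$ converge to $h$ weakly in $L^2(\lambda)$, so $\int_Hh\,d\lambda=\lambda(H)$. Since $h<1$ on $H$, the claim follows.

If the array is in $N$, then so is $\Gamma$, and hence $y\notin\Gamma$. As $N$ is countable and small sets form a proper $\sigma$-ideal, we can fix $i\in I$ such that
\begin{itemize}
\item[$(**)$] for every array in $N$ with $h(y)<1$, some $B_k(y,i)$ is positive.
\end{itemize}

Let $\la D_n:n\in\w\ra$ list the open dense subsets of $\IL(\G)$ lying in $N$, each infinitely often. Let $\la\dot O_{n,k}:k\in\w\ra$, $n\in\w$, list all sequences in $N$ whose $k$th term is a name for an open set of measure at most $2^{-k}$. We construct $T^*$ level by level. To each $t\in T^*$ extending the stem $s$ of $T$ we attach a triple $\la S^t,\dot O^t,g^t\ra\in N$, where $S^t$ has stem $t$, the function $g^t$ approximates $\dot O^t$ at $S^t$, and $g^t(y)<1$. To $s$ we attach $\la T,\dot O,g\ra$.

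Suppose that $t$ has been reached, and let $n=|t|-|s|$. Working in $N$, choose conditions $T^k\leq^0S^t$ forcing (\ref{approx}) for $\dot O^t$ and $g^t$, and let $B_k=\{a:t^\frown a\in T^k\}$. For $a\in B_k$ choose $T^{k,a}\leq^0(T^k)_{t^\frown a}$ capturing $D_n$, and choose $h_{k,a}$ approximating $\dot O^t\cup\dot O_{n,k}$ at $T^{k,a}$. Together with $m=|t|$ and $h=g^t$, this is an array in $N$. Let $k$ be given by $(**)$. The immediate successors of $t$ in $T^*$ are the nodes $t^\frown a$ with $a\in B_k(y,i)$, and to $t^\frown a$ we attach $\la T^{k,a},\dot O^t\cup\dot O_{n,k},h_{k,a}\ra$.

This defines $T^*\leq^0T$ with $T^*_t\leq S^t$ for all $t$. It forces $\dot a_m\in\Omega_m(y,i)$ for $m\geq|s|$. It is $N$-generic, because $S^t\in N$ captures $D_n$ whenever $|t|=|s|+n+1$.

Every null Borel set coded in $N[\dot G]$ is contained in some $\bigcap_k\dot O_{n,k}$. So it remains to show that $T^*_t\Vdash y\notin\dot O^t$ for all $t$. Otherwise some $S\leq T^*_t$ forces $[\sigma]\subset\dot O^t$, where $y\in[\sigma]$. The conditions deciding this inclusion form one of the sets $D_n$ with $n\geq|t|$. Hence $S^v\in D_n$ for all sufficiently long $v$ on a fixed branch of $S$. Such an $S^v$ is compatible with $S$, so it forces $[\sigma]\subset\dot O^t\subset\dot O^v$. Thus $g^v=1$ almost everywhere on $[\sigma]$. Since $g^v\in N$ and $y$ is random over $N$, we get $g^v(y)=1$, a contradiction.
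\end{proof}

\begin{lemma}\label{preserve}
If $\G$ passes a test, then $\IL(\G)$ preserves $\rand$ and forces that
$$\{p\in P\cap V:\exists i\in I\ \exists n\ \forall m\geq n\ (\dot a_m\in\Omega_m(p,i))\}$$
has outer measure $1$.
\end{lemma}
\begin{proof}
Let $N,y,\dot f_j,f_j,q_k$ be as in the definition of preserving $\rand$. By elementarity, $N$ contains a test passed by $\G$. In $N$, choose $g_k$ approximating $\dot O_k=\bigcup_{j\leq l}\bigcup_{n\geq k}\dot f_j(n)$ at $q_k$. Since $\int g_k\,d\lambda\leq(l+1)2^{1-k}$, there is $k$ with $g_k(y)<1$. Lemma~\ref{key} gives an $N$-generic $q\leq q_k$ forcing that $y\notin\dot O_k$ and that $y$ is random over $N[\dot G]$. As $q$ also forces $\dot f_j\uhr k=f_j\uhr k$, it is as required.

Suppose that $T$ forces the displayed set to be contained in an open set $\dot O$ of measure at most $r<1$. Let $g$ approximate $\dot O$ at $T$, and take $N$ as in Lemma~\ref{key}. Since $\int g\,d\lambda\leq r$, there is $y$ random over $N$ with $g(y)<1$. Now Lemma~\ref{key} gives a contradiction.
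\end{proof}

We turn to the construction of filters passing suitable tests. For $X\subset Z$ put $X^*=\{C\in K(Z):C\cap X\neq\emptyset\}$. This is a $\sigma$-image of $X$, and its complement is $K(Z\setminus X)$. If $X$ is Hurewicz, then so is $X^*$, because the union of a compact family of compact sets is compact, and $K(G)$ is a $G_\delta$-set whenever $G$ is.

\begin{lemma}\label{scheme}
Let $Z$ be compact and zero-dimensional, and let $X\subset Z$ be Hurewicz and not $\sigma$-compact. Then there is a scheme for $X$ or a scheme for $X^*\subset K(Z)$.
\end{lemma}
\begin{proof}
Let $Y=Z\setminus X$. We use the Hurewicz property in the following form.
\begin{itemize}
\item[(H)] Let $F\neq\emptyset$ be compact and let $\phi_j:F\to K(Z)$, $j<n$, be continuous. If all the sets $\{t\in F:\phi_j(t)\subset Y\}$ are dense, then they have a common point.
\end{itemize}
Indeed, choose a countable dense subset of each of these sets, and a $G_\delta$-set $G\subset Y$ containing all the corresponding values $\phi_j(t)$. Then each $\{t:\phi_j(t)\subset G\}$ is a dense $G_\delta$-subset of $F$.

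Let $\Sch_0$ be the filter of all $\U\subset\CO(Z)$ which contain every clopen superset of some $L\in K(Y)$. The argument depends on whether it is Fubini.
\smallskip

Case $a)$ \ $\Sch_0$ is Fubini. Let $\J$ be the $\sigma$-ideal generated by the compact subsets of $X$. Only (S2) has to be checked. Let $X'\notin\J$, and let $L_x\in K(Y)$ witness that $\U_x\in\Sch_0$. Removing a member of $\J$ from $X'$, we may assume that for every open $O\subset Z\times K(Z)$ the set $\{x\in X':\la x,L_x\ra\in O\}$ is either empty or not in $\J$. Let $F$ be the closure of $\{\la x,L_x\ra:x\in X'\}$.

The pairs $\la z,L\ra$ with $L\subset Y$ are dense in $F$. So are those with $z\in Y$: the first projection of a non-empty clopen subset of $F$ is compact and contains a set not in $\J$, hence it meets $Y$. By (H) there is $\la z,L\ra\in F$ with $\{z\}\cup L\subset Y$. Every clopen superset of $\{z\}\cup L$ contains $\{x\}\cup L_x$ for some $x\in X'$, which proves (S2).
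\smallskip

Case $b)$ \ $\Sch_0$ is not Fubini. Then there are $\Gamma\subset P$, a number $0\leq r<\lambda^*(\Gamma)$, and $L_p\in K(Y)$ for $p\in\Gamma$, such that every $L\in K(Y)$ has a clopen superset $U$ with $\lambda^*\{p\in\Gamma:L_p\subset U\}\leq r$.

For open $O\subset K(Z)$ let $H(O)$ be a hull of $\{p\in\Gamma:L_p\in O\}$, and let $H=H(K(Z))$. We ignore null sets, so that $O\mapsto H(O)$ commutes with countable unions. Let $\Sigma$ be the set of measurable maps $h:H\to K(Z)$ such that $h^{-1}[O]\subset H(O)$ for all clopen $O$. With the topology of convergence in measure, $\Sigma$ is Polish. Let $\nu_h$ be the image under $h$ of the normalized restriction of $\lambda$ to $H$. The map $h\mapsto\nu_h$ is continuous.

Suppose that $H$ is partitioned into countably many measurable sets $H_j\subset H(O_j)$, where the $O_j$ are clopen. Then some $h\in\Sigma$ maps each $H_j$ into $O_j$. To get it, split each $O_j$ into clopen sets of small diameter, split $H_j$ accordingly, repeat, and pass to the limit. In particular, $\Sigma\neq\emptyset$. We claim that:
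\begin{itemize}
\item[$(i)$] $\nu_h^*(X^*)>0$ for every $h\in\Sigma$;
\item[$(ii)$] for every compact $C\subset X^*$, the set $\{h:\nu_h(C)=0\}$ is comeager.
\end{itemize}
A compact subset of $K(Y)$ is contained in $K(L)$ for some $L\in K(Y)$, and hence in a clopen set $K(U)$ with $\lambda(H(K(U)))\leq r$. So its $\nu_h$-measure is at most $r/\lambda(H)<1$, which gives $(i)$. The set in $(ii)$ is a $G_\delta$-set, and we show that it is dense. Take $h\in\Sigma$ and a partition of $K(Z)$ into clopen sets $O$ of small diameter. No $L_p$ is in $C$, so $h^{-1}[O]\subset H(O\setminus C)$. Writing $O\setminus C$ as a countable union of clopen sets, we obtain $h'\in\Sigma$ mapping each $h^{-1}[O]$ into $O\setminus C$. It is close to $h$, and $\nu_{h'}(C)=0$.

We shall construct a scheme for $X^*$ from $(i)$ and $(ii)$. For the rest of the proof we write $Z,X,Y$ instead of $K(Z),X^*,K(Y)$. Note that (H) remains true. Let $\J$ consist of all $X'\subset X$ with $\nu_h^*(X')=0$ for comeager many $h$. By $(i)$, it is a proper $\sigma$-ideal.

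Let $\la\Sigma_j:j\in\w\ra$ list the non-empty members of a countable base of $\Sigma$, each infinitely often. Call a measure on $Z^n$ \emph{admissible} if it has the form $\prod_{j<n}\nu_{h_j}$ with $h_j\in\Sigma_j$. Call a closed subset of $Z^n$ \emph{$\delta$-thick} if every admissible measure gives it measure at least $1-\delta$. For $\U\subset\CO(Z)$ let
$$E_n(\U)=\{\bar z\in Z^n:\forall U\in\CO(Z)\ (\bar z\in U^n\Rightarrow U\in\U)\}.$$
This set is closed, $E_n(\U)\times Z\subset E_{n+1}(\U)$, and $E_n(\U\cap\U')=E_n(\U)\cap E_n(\U')$. Therefore
$$\Sch=\{\U:\forall\delta>0\ \exists n\ (E_n(\U)\text{ is $\delta$-thick})\}$$
is closed under supersets and finite intersections. It is proper by (S1), which we verify first.

Let $E=E_n(\U)$ be $\frac12$-thick. Call a subset of $Z^n$ negligible if some $\sigma$-compact subset of $X$ contains a coordinate of each of its points. By $(ii)$, each negligible set is null for some admissible measure, so $E$ is not negligible. Remove from $E$ all its negligible relatively open subsets. We get a compact $F\neq\emptyset$ with no non-empty negligible relatively open subsets. Hence every coordinate projection of a non-empty clopen subset of $F$ meets $Y$. By (H) there is $\bar z\in F\cap Y^n$, and the set of its coordinates witnesses (S1).

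To prove (S2), let $\U$ be the family appearing there, and fix $\delta>0$. Choose $n$ such that $X''=\{x\in X':E_n(\U_x)\text{ is $\delta$-thick}\}\notin\J$. Let $C$ be the closure of $X''$ in $Z$, and let $F$ be the closure of $\bigcup_{x\in X''}\{x\}\times E_n(\U_x)$. For $x\in C$ the section $F_x$ is $\delta$-thick, since it contains $\limsup_kE_n(\U_{x_k})$ whenever $x_k\in X''$ converge to $x$. The closed sets $\{h:\nu_h(C)\geq\eta\}$, $\eta>0$, have a non-meager union, so one of them contains $\Sigma_j$ for infinitely many $j$. Hence for large $n'$ and every admissible measure on $Z^{n'}$, with probability at least $1-\delta$ there is $j\in[n,n')$ with $z_j\in C$. By independence, with probability at least $1-2\delta$ such a $j$ exists and the least one satisfies $\la z_j,\bar z\uhr n\ra\in F$. In this event, for every clopen $U$ with $\bar z\in U^{n'}$ there is $x\in X''\cap U$ such that $U^n$ meets $E_n(\U_x)$, whence $U\in\U_x$. So $E_{n'}(\U)$ is $2\delta$-thick.

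Finally, we check that $\Sch$ is Fubini. Let now $\Gamma\subset P$ be arbitrary, $r<r'<\lambda^*(\Gamma)$, and $\U_p\in\Sch$ for $p\in\Gamma$. Set $\U=\{U:\lambda^*\{p\in\Gamma:U\in\U_p\}>r\}$. Given $\delta>0$, choose $n$ such that
$$\Gamma'=\{p\in\Gamma:E_n(\U_p)\text{ is $\delta(r'-r)$-thick}\}$$
has outer measure greater than $r'$. Let $H'$ be a hull of $\Gamma'$, let $H_U$ be a hull of $\{p\in\Gamma':U\in\U_p\}$, and let $H_{\bar z}=\bigcap\{H_U:\bar z\in U^n\}$. Fix an admissible $\nu$. The inequality $\nu\{\bar z:p\notin H_{\bar z}\}\leq\delta(r'-r)$ defines a Borel set of $p$ containing $\Gamma'$, so it holds for almost all $p\in H'$. By Fubini's theorem and Markov's inequality, $\lambda(H'\setminus H_{\bar z})<r'-r$ for all $\bar z$ outside a set of $\nu$-measure at most $\delta$. Such $\bar z$ satisfy $\lambda(H_{\bar z})>r$, and hence belong to $E_n(\U)$. Thus $E_n(\U)$ is $\delta$-thick.
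\end{proof}

\begin{lemma}\label{filter}
Suppose that $X\subset Z$ is Hurewicz and has a scheme $\la\J,\Sch\ra$. Then some filter $\G$ on $\Omega=\CO(Z\times P)$ passes both of the following tests.
\begin{itemize}
\item[(T1)] $I=X$, the small sets are those in $\J$, and
$$\Omega_m(p,x)=\{a:\la x,p\ra\in a\}.$$
\item[(T2)] $I$ is the set of increasing sequences $i=\la C^i_m:m\in\w\ra$ of compact subsets of $Z$ which cover $X$. A set $I'\subset I$ is small if some $\sigma$-compact subset of $Z\setminus X$ meets $\bigcup_mC^i_m$ for every $i\in I'$, and
$$\Omega_m(p,i)=\{a:a\cap(C^i_m\times\{p\})=\emptyset\}.$$
\end{itemize}
\end{lemma}
\begin{proof}
The $\sigma$-ideal in (T2) is proper because $X$ is Hurewicz. In this proof a \emph{pair} is a pair $w=\la W,W'\ra$ of disjoint clopen subsets of $Z\times P$. There are countably many pairs, and we order them by coordinatewise inclusion. For $U\in\CO(Z)$ let $w|U=\la W\cap(U\times P),W'\ra$. A non-empty upward closed family $\HH$ of pairs is \emph{robust} if every $w\in\HH$ satisfies:
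\begin{itemize}
\item[(R1)] each $q\in P$ has a clopen neighborhood $Q$ with
$$\la W\setminus(Z\times Q),W'\setminus(Z\times Q)\ra\in\HH;$$
\item[(R2)] each compact $L\subset Z\setminus X$ has a clopen superset $U$ with
$$\la W,W'\setminus(U\times P)\ra\in\HH;$$
\item[(R3)] $\{U\in\CO(Z):w|U\in\HH\}\in\Sch$.
\end{itemize}
In (R1) and (R2), smaller neighborhoods work as well.

First we show that the intersection of two robust families $\HH_0,\HH_1$ is robust. Conditions (R1)--(R3) are immediate, so we only need a common element. Take $w_j=\la W_j,W_j'\ra\in\HH_j$. By (R3) and (S1) there is a compact $L\subset Z\setminus X$ with $w_0|U\in\HH_0$ for all clopen $U\supset L$. Applying (R2) to $w_1$ and $L$, we can shrink both pairs within their families so that $W_0\cap W_1'=\emptyset$. Repeating this with the roles exchanged, we also get $W_1\cap W_0'=\emptyset$. Then $\la W_0\cup W_1,W_0'\cup W_1'\ra$ is a pair, and it lies in $\HH_0\cap\HH_1$. Consequently the sets
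$$A(\HH)=\{a\in\Omega:\la a,(Z\times P)\setminus a\ra\in\HH\},\qquad\HH\text{ robust},$$
generate a filter $\G$.

Next, suppose that for each $p\in\Gamma$ we have a non-empty upward closed family $\HH_p$ satisfying (R2), (R3), and (R1) for all $q\neq p$. We claim that for $r<\lambda^*(\Gamma)$ the family
$$\HH(\Gamma,r)=\{w:\lambda^*\{p\in\Gamma:w\in\HH_p\}>r\}$$
is robust. For (R1) and (R2), let $Q$, respectively $U$, run through a decreasing neighborhood base, and use the continuity of $\lambda^*$. The single point $p=q$ does not affect outer measure. Condition (R3) holds because $\Sch$ is Fubini.

To see that $\HH(\Gamma,r)\neq\emptyset$, pick $w_p\in\HH_p$. There are finitely many sets $\Gamma_1,\dots,\Gamma_n\subset\Gamma$, on each of which $w_p$ is constant, and $\delta>0$ such that $\lambda^*(\bigcup_j\Gamma_j)>r+n\delta$. The families $\HH(\Gamma_j,\lambda^*(\Gamma_j)-\delta)$ are non-empty, hence robust, so they have a common element $w$. A hull of $\{p\in\Gamma_j:w\in\HH_p\}$ covers a hull of $\Gamma_j$ up to measure $\delta$. Taking unions, we get $w\in\HH(\Gamma,r)$.

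Now consider either test, and let $m,\Gamma,r,I_p,A_{p,i}$ be as in Definition~\ref{def1}(2). Choose robust $\HH_{p,i}$ with $A(\HH_{p,i})\subset A_{p,i}$. Let $I_p(w)$ be the set of all $i\in I_p$ such that $w\in\HH_{p,i}$ and
$$\la i,p\ra\in W\ \text{ in case (T1)},\qquad C^i_m\times\{p\}\subset W'\ \text{ in case (T2)}.$$
Let $\HH_p$ be the family of those $w$ for which $I_p(w)$ is not small. It suffices to show that these families satisfy the assumptions of the claim. Indeed, then $A(\HH(\Gamma,r))\in\G$, and this set is contained in the one displayed in Definition~\ref{def1}(2).

Clearly $\HH_p$ is upward closed. Given $i\in I_p$, use (R1) to find a pair in $\HH_{p,i}$ disjoint from $Z\times Q$ for some clopen $Q\ni p$. Add $Z\times Q$ to its first coordinate in case (T1), and to its second one in case (T2). We get $w$ with $i\in I_p(w)$. Since there are only countably many pairs, $\HH_p\neq\emptyset$.

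Let $w\in\HH_p$. If $q\neq p$, then each $i\in I_p(w)$ stays in this set when $w$ is shrunk as in (R1) using a sufficiently small $Q$. There are countably many $Q$, so one of them works for a non-small set of $i$. The same argument gives (R2), provided that in case (T2) we first discard the small set of those $i$ for which $C^i_m$ meets $L$.

For (R3), remove from $I_p(w)$ all those sets $I_p(w|U)$ which are small. The remaining set $I'$ is not small, and $w|U\in\HH_p$ whenever $I_p(w|U)$ meets $I'$. For $i\in I'$ we have $\U_i=\{U:w|U\in\HH_{p,i}\}\in\Sch$. In case (T2), $i\in I_p(w|U)$ for all $U\in\U_i$, so any single $i\in I'$ yields (R3). In case (T1), $i\in I_p(w|U)$ whenever $i\in U\in\U_i$, so (R3) follows from (S2).
\end{proof}

Menger sets which are not Hurewicz will be handled by the Miller forcing. Its conditions are the trees of increasing finite sequences of natural numbers in which every node extends to a splitting node, and every splitting node has infinitely many immediate successors. Call $\A\subset[\w]^\w$ \emph{unbounded} if for every partition of $\w$ into finite intervals, some member of $\A$ misses infinitely many of them. For an increasing $u\in\w^\w$ and $D\subset\w$ let $D[u]=\bigcup_{n\in D}[u(n),u(n+1))$.

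\begin{lemma}\label{miller}
In $V$, let $\A$ be unbounded and $D\subset\w$. If $u$ is a Miller real over $V$, then some $A\in\A$ satisfies $A\subset^*D[u]$ or $A\subset^*(\w\setminus D)[u]$.
\end{lemma}
\begin{proof}
Let $T$ be a condition with a non-empty stem. If the splitting nodes $s$ with $|s|-1\in D$ are cofinal in $T$, then $T$ has an extension which splits only at such nodes. Otherwise it has an extension with no such splitting nodes. By symmetry, assume that $|s|-1\in D$ for all splitting $s\in T$.

For splitting $s$ and $s^\frown k\in T$, let $t$ be the shortest splitting node extending $s^\frown k$, and let $J_{s,k}=[k,\max t]$. Choose an interval partition such that for each $s$, all but finitely many of its intervals contain some $J_{s,k}$. Let $A\in\A$ miss infinitely many of these intervals. At each splitting node $s$ keep only those $k$ with $J_{s,k}\cap A=\emptyset$. This gives a condition $T'\leq T$. For every branch $u$ of $T'$ and all large $n$, if $A$ meets $[u(n),u(n+1))$, then $u\uhr(n+1)$ is splitting, so $n\in D$. Thus $T'$ forces $A\subset^*D[\dot u]$.
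\end{proof}

\begin{proof}[Proof of Theorem~\ref{images}]
Let $V$ satisfy GCH and $\diamondsuit(\{\alpha<\w_2:\mathrm{cf}(\alpha)=\w_1\})$. We define a countable support iteration of length $\w_2$, and write $V_\alpha$ for its $\alpha$th model. If $\mathrm{cf}(\alpha)=\w_1$, the diamond sequence may provide a name for a set $X_\alpha\subset2^\w$. Suppose that $X_\alpha$ is Hurewicz and not $\sigma$-compact in $V_\alpha$. Then we apply Lemmata~\ref{scheme} and \ref{filter} in $V_\alpha$ to get a filter $\G$ for $X_\alpha$ or for $X_\alpha^*$, and force with $\IL(\G)$. In all other cases we use the Miller forcing.

The iterands are proper and have size $\w_1$, the iteration is $\w_2$-c.c., and CH holds in all intermediate models. Over each $V_\alpha$, the rest of the iteration is equivalent to a countable support iteration of posets preserving $\rand$. By Lemmata~\ref{iteration} and \ref{preserve}, a set of outer measure $1$ in some $V_\alpha$ has outer measure $1$ in $V_{\w_2}$.

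In $V_{\w_2}$, let $X\subset2^\w$ be Menger and not $\sigma$-compact. No new reals appear at stages of uncountable cofinality. So the usual closure argument and the diamond sequence give cofinally many $\alpha$ of cofinality $\w_1$ such that $X_\alpha=X\cap V_\alpha$ and
\begin{equation}\label{reflect}
\la H(\w_1)^{V_\alpha},\in,X_\alpha\ra\prec\la H(\w_1)^{V_{\w_2}},\in,X\ra.
\end{equation}
Here and below, Borel sets are identified with their codes.
\smallskip

Case $a)$ \ $X$ is Hurewicz. Fix $\alpha$ as above. By (\ref{reflect}), $X_\alpha$ is Hurewicz and not $\sigma$-compact in $V_\alpha$. Let $\tilde X$ be $X$ or $X^*$, according to whether the filter at stage $\alpha$ was constructed for $X_\alpha$ or for $X_\alpha^*$. Let $\la a_m:m\in\w\ra$ be the generic sequence added at this stage, and let $R=\bigcup_n\bigcap_{m\geq n}a_m$. This set is $\sigma$-compact.

Let $\Gamma_1,\Gamma_2\in V_{\alpha+1}$ be the sets given by Lemma~\ref{preserve} for (T1) and (T2). Both have outer measure $1$ in $V_{\w_2}$, and clearly $\Gamma_1\subset R[\tilde X]$. If $p\in\Gamma_2$ is witnessed by $i$, then $R$ is disjoint from $\bigcup_mC^i_m\times\{p\}$, since the sets $C^i_m$ increase. By (\ref{reflect}), they still cover $\tilde X$ in $V_{\w_2}$. Hence $\Gamma_2\cap R[\tilde X]=\emptyset$, and $R[\tilde X]$ is a non-measurable $\sigma$-image of $X$.
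\smallskip

Case $b)$ \ $X$ is not Hurewicz. Identify $P$ with $\mathcal P(\w)$. Then $X$ has an unbounded continuous image in $[\w]^\w$. Its closure $\A$ under almost supersets is a $\sigma$-image of $X$. The family $\A^+=\{B:\w\setminus B\notin\A\}$ is also closed under almost supersets, and it is unbounded. Indeed, otherwise there is an interval partition $\la J_n:n\in\w\ra$ such that $\bigcup_{n\in D}J_n\in\A$ exactly when $D$ is infinite. This makes the non-Menger space $[\w]^\w$ a $\sigma$-image of $X$.

Fix $\alpha$ as above such that the relation producing $\A$ from $X$ is coded in $V_\alpha$. By (\ref{reflect}), $\A\cap V_\alpha$ and $\A^+\cap V_\alpha$ belong to $V_\alpha$ and are unbounded there, and a Miller real $u$ is added at stage $\alpha$. The set $E=\{D:D[u]\in\A\}$ is a $\sigma$-image of $X$, and it is invariant under finite changes.

Let $D\in P\cap V_\alpha$. By Lemma~\ref{miller} for $\A\cap V_\alpha$, one of $D$ and $\w\setminus D$ is in $E$. By the same lemma for $\A^+\cap V_\alpha$, one of them is not. Since $P\cap V_\alpha$ is not null and complementation preserves $\lambda$, neither $E$ nor $P\setminus E$ is null. By the zero-one law, $E$ is not measurable.
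\end{proof}

It remains to deduce Theorem~\ref{main}. The implication $(1)\Rightarrow(2)$ holds in ZFC \cite{DGL95}. So does $(2)\Rightarrow(3)$, by an argument of Bouziad \cite{Bou96}: if $M$ is a weakly compact set of Borel probability measures on $Y$, then the open sets $U$ with $\nu(U)>1-\e$ for all $\nu\in M$ form a Scott open family. Consonance and outer regularity then give a compact $L$ with $\nu(L)\geq1-\e$ for all $\nu\in M$.

For $(3)\Rightarrow(1)$, work in the model of Theorem~\ref{images}. Let $Y\neq\emptyset$ satisfy $(3)$, let $Z$ be a metrizable compactification of $Y$, and let $\pi:2^\w\to Z$ be a continuous surjection. The set $X=\pi^{-1}[Z\setminus Y]$ is a $\sigma$-image of $Z\setminus Y$. By Lemma~\ref{remainder}, it is Menger and all its $\sigma$-images in $2^\w$ are measurable. Hence $X$ is $\sigma$-compact, and so is $Z\setminus Y$. Therefore $Y$ is Polish. \hfill$\Box$

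\begin{thebibliography}{99}

\bibitem{BarJud95} T. Bartoszy\'nski, H. Judah, \emph{Set Theory: On the Structure of the Real Line}, A K Peters, 1995.

\bibitem{BlaLaf89} A. Blass, C. Laflamme, \emph{Consistency results about filters and the number of inequivalent growth types}, J. Symbolic Logic 54 (1989).

\bibitem{BlaShe89} A. Blass, S. Shelah, \emph{Near coherence of filters III: a simplified consistency proof}, Notre Dame J. Formal Logic 30 (1989).

\bibitem{Bog07} V. I. Bogachev, \emph{Measure Theory}, Vol. II, Springer, 2007.

\bibitem{Bou96} A. Bouziad, \emph{Borel measures in consonant spaces}, Topology Appl. 70 (1996).

\bibitem{Cox83} G. V. Cox, \emph{On Prohorov spaces}, Fund. Math. 116 (1983).

\bibitem{DGL95} S. Dolecki, G. H. Greco, A. Lechicki, \emph{When do the upper Kuratowski topology (homeomorphically, Scott topology) and the co-compact topology coincide?}, Trans. Amer. Math. Soc. 347 (1995).

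\bibitem{Gol93} M. Goldstern, \emph{Tools for your forcing construction}, in: Set Theory of the Reals, Israel Math. Conf. Proc. 6, 1993.

\bibitem{HSZ24} V. Haberl, P. Szewczak, L. Zdomskyy, \emph{Menger and consonant sets in the Sacks model}, arXiv:2406.05457.

\bibitem{Jor20} F. Jordan, \emph{Consonant spaces and topological games}, Topology Appl. 274 (2020).

\bibitem{JudShe90} H. Judah, S. Shelah, \emph{The Kunen--Miller chart (Lebesgue measure, the Baire property, Laver reals and preservation theorems for forcing)}, J. Symbolic Logic 55 (1990).

\bibitem{JMSS96} W. Just, A. W. Miller, M. Scheepers, P. J. Szeptycki, \emph{The combinatorics of open covers II}, Topology Appl. 73 (1996).

\bibitem{KanRee00} V. Kanovei, M. Reeken, \emph{On Ulam's problem concerning the stability of approximate homomorphisms}, Proc. Steklov Inst. Math. 231 (2000).

\bibitem{Kru22} M. Krupski, \emph{Games and hereditary Baireness in hyperspaces and spaces of probability measures}, J. Inst. Math. Jussieu 21 (2022).

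\bibitem{Lar09} P. B. Larson, \emph{The filter dichotomy and medial limits}, J. Math. Log. 9 (2009).

\bibitem{Lav76} R. Laver, \emph{On the consistency of Borel's conjecture}, Acta Math. 137 (1976).

\bibitem{NogSha96} T. Nogura, D. Shakhmatov, \emph{When does the Fell topology on a hyperspace of closed sets coincide with the meet of the upper Kuratowski and the lower Vietoris topologies?}, Topology Appl. 70 (1996).

\bibitem{Pre73} D. Preiss, \emph{Metric spaces in which Prohorov's theorem is not valid}, Z. Wahrscheinlichkeitstheorie verw. Gebiete 27 (1973).

\bibitem{Pro56} Yu. V. Prohorov, \emph{Convergence of random processes and limit theorems in probability theory}, Theory Probab. Appl. 1 (1956).

\bibitem{RepZdo20} D. Repov\v{s}, L. Zdomskyy, \emph{$M$-separable spaces of functions are productive in the Miller model}, Ann. Pure Appl. Logic 171 (2020).

\bibitem{Sol00} S. Solecki, \emph{Filters and sequences}, Fund. Math. 163 (2000).

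\end{thebibliography}

\end{document}
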